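\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Rm}{\mathcal{R}}\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\h}{\mathfrak{h}}\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\SO}{SO}

\title{Rational ellipticity from lower bounds on the curvature operator}
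\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed, simply connected $n$-manifold with sectional curvature at least $1$ and curvature operator at least $-\epsilon(n)$ is rationally elliptic, and in fact has singly generated rational cohomology. No symmetry, lower volume bound or upper curvature bound is assumed. This result, and a counterpart for positive Ricci curvature, follow from a more general one which controls the rational homotopy type of a collapsing sequence by the invariants of a compact group.
\end{abstract}

\maketitle

\section{Introduction}

A closed, simply connected manifold is called \emph{rationally elliptic} when all but finitely many of its homotopy groups are finite. According to the Bott-Grove-Halperin conjecture, this should be the case for every such manifold of non-negative, or even almost non-negative, sectional curvature. The conjecture is open already in positive curvature.

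Most of the evidence for it concerns manifolds with symmetry. Rational ellipticity holds in cohomogeneity one \cite{GH87}, for polar actions with flat or spherical sections \cite{GZ12}, and in cohomogeneity two under almost non-negative curvature \cite{GWY19}. Khalili Samani and Radeschi \cite{KR23} derived these results from a single criterion on the orbit space, based on the entropy obstruction in \cite{PP06}, and went on to study cohomogeneity three \cite{KR25}.

Without symmetry, the basic known case is that of non-negative \emph{curvature operator} $\Rm$, where $M$ has the rational homotopy type of a symmetric space (Gallot-Meyer \cite{GM75}). Once $\Rm$ is allowed to be slightly negative, with the diameter bounded, new manifolds appear (Herrmann-Sebastian-Tuschmann \cite{HST13}). The results closest to ours are the following:
\begin{itemize}
\item The rational Betti numbers satisfy $b_p(M)\leq\binom np$ (Gromov and Gallot, cf. \cite{Ber88}, and Petersen-Wink \cite{PW21} for weaker assumptions).
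\item Under a lower volume bound, $M$ admits a metric with $\Rm\geq0$ (Bamler, Cabezas-Rivas and Wilking \cite{BCW19}).
\item Under an upper curvature bound, $\chi(M)\geq 0$ (Cai \cite{Cai26}).
\end{itemize}

Our main result gives rational ellipticity with neither of these additional bounds.

\begin{maintheorem}\label{T:sec}
For every $n\geq2$ there is $\epsilon(n)>0$ with the following property. If $M$ is a closed, simply connected Riemannian $n$-manifold with $\sec\geq1$ and $\Rm\geq-\epsilon(n)$, then $H^*(M;\Q)$ is generated by one element. In particular, $M$ is rationally elliptic.
\end{maintheorem}

In positive Ricci curvature we prove the following:

\begin{maintheorem}\label{T:ric}
For every $n\geq2$ there is $\epsilon(n)>0$ with the following property. If $M$ is a closed, simply connected Riemannian $n$-manifold with $\Ric\geq n-1$ and $\Rm\geq-\epsilon(n)$, then there is a compact, simply connected symmetric space $S$ of dimension $n$ such that $b_p(M)\leq b_p(S)$ for all $p$. If moreover $n\leq7$, then $M$ is rationally elliptic.
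\end{maintheorem}

\begin{remark}\label{R:measure}\leavevmode
\begin{enumerate}
\item Both theorems allow arbitrary collapse, as thin spheres of revolution show. They also cover metrics near that of $\CP^m$, so they are not vanishing theorems.
\item Symmetric spaces are rationally elliptic. Hence Theorem \ref{T:ric} gives, in every dimension, all the upper bounds on rational Betti numbers that the conjecture predicts, such as the sharp bound $b_2(M)\leq n/2$ (cf. \cite{FH79}).
\item The curvature conditions are only needed in measure. Suppose that $\Rm\geq-1$ and $\diam M\leq D$, and that $\sec\geq\delta>0$ (respectively $\Ric\geq\delta$) on a set of volume at least $\delta\Vol(M)$. Then the same conclusions hold if $\Rm\geq-\epsilon$ outside a set of volume $\epsilon\Vol(M)$, where $\epsilon=\epsilon(n,D,\delta)$.
\end{enumerate}
\end{remark}

Theorems \ref{T:sec} and \ref{T:ric} are consequences of a more general result, which assumes no positivity. Call a sequence $M_i$ of closed, connected, oriented Riemannian $n$-manifolds \emph{admissible} if $\diam M_i\leq D$, $\Rm\geq-1$, and the average over $M_i$ of the negative part of the lowest eigenvalue of $\Rm$ tends to zero. Below we identify $\Lambda^2\R^n$ with $\so(n)$, and $\tr(\Rm|_U)$ is the trace of the quadratic form $\Rm$ on a subspace $U$.

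\begin{maintheorem}\label{T:general}
Let $M_i$ be an admissible sequence. There is a closed subgroup $H\subseteq\SO(n)$, with Lie algebra $\h$ and algebra of invariants $\A=(\Lambda^*\R^n)^H$, such that the following hold along a subsequence.
\begin{enumerate}
\item There are $\eta_i\to0$ and sets $G_i\subseteq M_i$ with $\Vol(G_i)/\Vol(M_i)\to1$, such that every point of $G_i$ has an orthonormal frame in which $\Rm\geq-\eta_i$ and $\tr(\Rm|_{\h^\perp})\leq\eta_i$.
\item $b_p(M_i)\leq\dim\A^p$ for all $p$. If $\A$ is generated by one element, so is $H^*(M_i;\Q)$.
\item If the $M_i$ are simply connected and $\A$ is a complete intersection (cf. Section \ref{SS:rht}), then the $M_i$ are rationally elliptic.
\end{enumerate}
\end{maintheorem}

One should think of $H$ as the holonomy group of the sequence. Earlier work relates small eigenvalues to holonomy (Ballmann-Br\"uning-Carron \cite{BBC03}) and studies collapse under a lower bound on $\Rm$ (Lott \cite{Lot14}). The main point here is that Hodge theory remains uniformly bounded in $L^\infty$ under collapse. This allows us to perturb a Sullivan model of $\A$ into an exact one for $M_i$, without ever describing the collapse.

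\begin{remark}
These results fall short of the conjecture, and also of its version for almost non-negative curvature operator. Even in Theorem \ref{T:ric}, we do not prove rational ellipticity for $n\geq8$. The missing ingredient there is control of the components of $H$. For instance, the holonomy group of the antipodal quotient $(S^2)^4/\Z_2$ has $\dim\A^4=6$, and we cannot exclude that this group arises from a collapsing sequence of simply connected manifolds.
\end{remark}

The paper is organized as follows. Section \ref{S:prelim} collects the analytic and algebraic background. In Section \ref{S:general} we construct $H$ and prove Theorem \ref{T:general}. In Section \ref{S:positive} we identify the identity component of $H$ and prove Theorems \ref{T:sec} and \ref{T:ric}.

\section{Preliminaries}\label{S:prelim}

In this section $M$ is a closed, connected, oriented $n$-manifold with $\Rm\geq-1$ and $\diam M\leq D$. Throughout the paper, integrals and $L^p$-norms refer to the volume measure normalized to have mass one. The letter $C$ denotes constants which do not depend on the manifold.

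\subsection{The Bochner formula}

We let $e\wedge f$ act on $\R^n$ by $v\mapsto\langle e,v\rangle f-\langle f,v\rangle e$, so that $\langle Xv,w\rangle=\langle X,v\wedge w\rangle$ for $X\in\so(n)$. A \emph{tensor space} is an $\SO(n)$-invariant subspace $V$ of a finite sum of tensor powers of $\R^n$. A tensor field of type $V$ is an equivariant map from the oriented orthonormal frame bundle of $M$ to $V$. Given such a field $T$, let
\[
q(T)=\sum_\alpha\lambda_\alpha|X_\alpha T|^2,
\]
where the $X_\alpha$ form an orthonormal basis of eigenvectors of $\Rm$, with eigenvalues $\lambda_\alpha$.

This is the curvature term of the Lichnerowicz Laplacian (cf. \cite[Ch. 9]{Pet16}). In particular, it is a sum of contractions of $T$ with the skew-symmetrization of $\nabla^2T$, and one integration by parts gives
\begin{equation}\label{E:q}
\Big|\int_Mq(T)\Big|\leq C\|\nabla T\|_2^2.
\end{equation}
On differential forms, the Hodge Laplacian $\Delta=dd^*+d^*d$ satisfies
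\begin{equation}\label{E:bochner}
\langle\Delta\omega,\omega\rangle=\langle\nabla^*\nabla\omega,\omega\rangle+q(\omega).
\end{equation}

\subsection{The heat flow}

By Li and Yau \cite{LY80,LY86}, the first non-zero eigenvalue of $\Delta$ on functions is at least $1/C$, and the heat kernel at time $1$, taken with respect to the normalized measure, is at most $C$. We need the following standard consequence of \eqref{E:bochner}.

\begin{lemma}\label{L:heat}
For every $p$-form $\omega$ and $0<t\leq2$,
\[
\|d^*e^{-t\Delta}\omega\|_\infty\leq Ct^{-1/2}\|\omega\|_\infty,\qquad \|e^{-\Delta}\omega\|_\infty\leq C\|\omega\|_2.
\]
\end{lemma}

\begin{proof}
Both $\omega_t=e^{-t\Delta}\omega$ and $\xi_t=(d+d^*)\omega_t$ solve the heat equation. Since $\Rm\geq-1$, every solution $\zeta$ satisfies
\[
(\partial_t+\Delta)|\zeta|^2\leq-2|\nabla\zeta|^2+C|\zeta|^2.
\]
Hence $|\omega_1|^2\leq Ce^{-\Delta}|\omega|^2$, which gives the second estimate. Moreover $|\xi_t|^2\leq n|\nabla\omega_t|^2$, so $u=|\omega_t|^2+\frac tn|\xi_t|^2$ satisfies $(\partial_t+\Delta)u\leq Cu$. The first estimate now follows from the maximum principle.
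\end{proof}

\subsection{Rational homotopy}\label{SS:rht}

We write $\Lambda W$ for the free graded commutative algebra on a graded real vector space $W$. A finite dimensional graded algebra is a \emph{complete intersection} if it has the form
\[
\A=\R[x_1,\dots,x_r]/(f_1,\dots,f_r)\otimes\Lambda(z_1,\dots,z_s),
\]
where the $x_j$ have positive even degree, the $z_k$ have positive odd degree, and the $f_j$ form a regular sequence of homogeneous polynomials without linear terms. Its \emph{Koszul model} is $(\Lambda W,d_0)$, where $W$ has basis $x_j,y_j,z_k$ and
\[
d_0x_j=d_0z_k=0,\qquad d_0y_j=f_j.
\]
The cohomology of this model is $\A$. If $\B$ is any commutative differential graded algebra with $H^*(\B)\cong\A$, there is a quasi-isomorphism $(\Lambda W,d_0)\to\B$. It is obtained by choosing cocycles for the $x_j$ and $z_k$, and primitives for the $f_j$.

For a closed, simply connected $n$-manifold $M$, the minimal model of the de Rham algebra has $\dim\pi_j(M)\otimes\Q$ generators of degree $j$. Ellipticity can be checked in a finite range of degrees:

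\begin{theorem}[{\cite[Theorem 33.3]{FHT01}}]\label{T:gap}
If $M$ is not rationally elliptic, then for every $k\geq1$ there is $j$ with $k<j<k+n$ and $\pi_j(M)\otimes\Q\neq0$.
\end{theorem}

\subsection{Ekeland's principle}\label{SS:ekeland}

Let $f\geq0$ be a continuous function on a Banach space, and suppose $f(u^0)\leq s$ with $s>0$. By \cite{Eke74}, there is a point $u$ such that $\|u-u^0\|\leq\sqrt s$, $f(u)\leq s$, and
\[
f(v)\geq f(u)-\sqrt s\,\|v-u\|\qquad\text{for all }v.
\]

\section{The proof of Theorem \ref{T:general}}\label{S:general}

Fix an admissible sequence $M_i$, and let $\nu_i:M_i\to[0,1]$ be the negative part of the lowest eigenvalue of $\Rm$, so that $\int\nu_i\to0$. In order to avoid passing repeatedly to subsequences, we take all limits in this section along a fixed non-principal ultrafilter. The expression ``for almost all $i$'' refers to this ultrafilter.

We begin by constructing $H$. A sequence $T=(T_i)$ of smooth tensor fields of type $V$ is \emph{almost parallel} if $\|T_i\|_\infty$ is bounded and $\|\nabla T_i\|_2\to0$. For every invariant polynomial $f$ on $V$, the Poincar\'e inequality shows that $f(T_i)$ converges in $L^2$ to a constant. Finitely many invariant polynomials separate the orbits. Hence there is a unique $\SO(n)$-orbit $O(T)\subset V$ such that the distance from $T_i$ to $O(T)$ tends to zero in measure.

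Among the almost parallel sequences of all types, choose $T$ so that the isotropy groups of $O(T)$ have the smallest dimension and, subject to this, the fewest components. Fix $\tau\in O(T)$, and let $H$ be its isotropy group.

Let $V'$ be another tensor space, and let $\sigma\in(V')^H$. We extend the map $g\tau\mapsto g\sigma$ to a smooth, compactly supported, equivariant map $F_\sigma:V\to V'$. To do so, we compose it with the closest-point projection to $O(T)$, and multiply by a fixed invariant cut-off function which equals $1$ near $O(T)$. The fields
\[
\sigma_i:=F_\sigma(T_i)
\]
depend linearly on $\sigma$. They form an almost parallel sequence, since $|\nabla\sigma_i|\leq C|\nabla T_i|$.

\begin{lemma}\label{L:holonomy}
For every almost parallel sequence $T'$ of type $V'$, there is a unique $\sigma\in(V')^H$ such that $\|T'_i-\sigma_i\|_2\to0$. This correspondence preserves inner products and wedge products in the limit.
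\end{lemma}

\begin{proof}
The pair $(T,T')$ is almost parallel, and its orbit contains a point $(\tau,\sigma)$. The isotropy group of this point is contained in $H$, so it equals $H$ by the choice of $T$. Thus $\sigma\in(V')^H$. The map $(v,v')\mapsto v'-F_\sigma(v)$ vanishes on the orbit of $(\tau,\sigma)$. Therefore $T_i'-\sigma_i$ tends to zero in measure and, being bounded, in $L^2$.

Wherever the cut-off function equals $1$, there is one frame in which all the fields $\sigma_i$ take the value $\sigma$. This happens on sets whose measure tends to $1$, which proves the remaining assertions.
\end{proof}

\begin{lemma}\label{L:curvature}
Statement (1) of Theorem \ref{T:general} holds.
\end{lemma}

\begin{proof}
Let $q^+$ be defined like $q$, using the operator $\Rm^+=\Rm+\nu_i\operatorname{Id}\geq0$. By \eqref{E:q},
\[
0\leq\int q^+(\tau_i)\leq C\|\nabla\tau_i\|_2^2+C\int\nu_i\longrightarrow0.
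\]
Hence $q^+(\tau_i)$ and $\nu_i$ tend to zero in measure. The non-negative quadratic form $X\mapsto|X\tau|^2$ on $\so(n)$ has kernel $\h$. Since $\Rm^+\geq0$, it follows that $\tr(\Rm^+|_{\h^\perp})\leq Cq^+(\tau_i)$ in any frame in which $\tau_i=\tau$. Such frames exist on sets whose measure tends to $1$.
\end{proof}

Next, we compare $\A=(\Lambda^*\R^n)^H$ with the de Rham algebra $\Omega^*(M_i)$.

\begin{lemma}\label{L:spectrum}
The first $\dim\A^p$ eigenvalues of $\Delta$ on $p$-forms of $M_i$ tend to zero. There is $c>0$ such that all the others are at least $c$, for almost all $i$.
\end{lemma}

\begin{proof}
The first statement follows from the min-max principle, applied to the forms $\sigma_i$ with $\sigma\in\A^p$. Conversely, let $\omega_i$ be eigenforms of unit $L^2$-norm with eigenvalues $\mu_i\to0$. They are uniformly bounded by Lemma \ref{L:heat}, and \eqref{E:bochner} gives
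\[
\|\nabla\omega_i\|_2^2\leq\mu_i+C\|\omega_i\|_\infty^2\int\nu_i\longrightarrow0.
\]
Thus they are almost parallel. By Lemma \ref{L:holonomy}, there are at most $\dim\A^p$ mutually orthogonal sequences of this kind.
\end{proof}

Let $\A_i\subset\Omega^*(M_i)$ be the sum of the eigenspaces with eigenvalue less than $c$, and let $P_i$ be the orthogonal projection onto $\A_i$. Then $P_i$ commutes with $d$, and $\A_i^0$ consists of the constants. Lemmas \ref{L:heat} and \ref{L:spectrum} give
\begin{equation}\label{E:P}
\|P_i\omega\|_\infty\leq C\|\omega\|_2,\qquad\|dP_i\omega\|_\infty\leq o(1)\|\omega\|_2.
\end{equation}
The operator $h_i=\int_0^\infty d^*e^{-t\Delta}(1-P_i)\,dt$ satisfies
\begin{equation}\label{E:h}
dh_i+h_id=1-P_i,\qquad\|h_i\omega\|_\infty\leq C\|\omega\|_\infty.
\end{equation}
Indeed, for $t\leq2$ the integrand has norm at most $Ct^{-1/2}$ on $L^\infty$. For $t\geq2$ we write it as $(d^*e^{-\Delta})\,e^{-\Delta}\,e^{-(t-2)\Delta}(1-P_i)$, and its norm is at most $Ce^{-c(t-2)}$.

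Let $\B_i$ be the completion of $\Omega^*(M_i)$ in the norm $\|\omega\|=\|\omega\|_\infty+\|d\omega\|_\infty$. The wedge product and the operators $d$, $P_i$, $h_i$ extend to $\B_i$, with bounds independent of $i$. By \eqref{E:h}, the inclusions $\A_i\subset\Omega^*(M_i)\subset\B_i$ are quasi-isomorphisms of complexes. Finally, let $\B$ be the differential graded algebra of bounded sequences $\omega_i\in\B_i$, modulo those with $\|\omega_i\|\to0$. The $P_i$ induce a projection $P$ on $\B$.

\begin{proposition}\label{P:limit}
There is an isomorphism of algebras $H^*(\B)\cong\A$. Moreover, statement (2) of Theorem \ref{T:general} holds for almost all $i$.
\end{proposition}

\begin{proof}
By \eqref{E:h}, $P$ is chain homotopic to the identity, and by \eqref{E:P} the differential vanishes on $P\B$. Thus $H^*(\B)=P\B$, with the product $P(\omega\wedge\omega')$.

As in Lemma \ref{L:spectrum}, bounded sequences $\omega_i\in\A_i$ are almost parallel. Hence Lemma \ref{L:holonomy} defines a linear map $P\B\to\A$, which is injective by \eqref{E:P}. Every almost parallel sequence of forms satisfies
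\[
c\,\|\omega_i-P_i\omega_i\|_2^2\leq\|d\omega_i\|_2^2+\|d^*\omega_i\|_2^2\longrightarrow0.
\]
Applying this to the forms $\sigma_i$ shows that the map is surjective. Applying it to wedge products shows that the map is multiplicative.

Since $\A_i$ computes the cohomology of $M_i$, we have $b_p(M_i)\leq\dim\A^p$. Suppose now that $\A$ is generated by one element $\sigma$. If $\sigma$ has odd degree, then it is a multiple of the volume form, and $M_i$ is a rational homology sphere. If $\sigma$ has even degree, then $\A_i$ lies in even degrees, so it is the space of harmonic forms. Whenever $\sigma^k\neq0$, multiplicativity gives $P_i((P_i\sigma_i)^k)\neq0$ for almost all $i$. Hence $P_i\sigma_i$ generates the real cohomology of $M_i$, and the rational cohomology is singly generated as well.
\end{proof}

For the rest of the section, assume that $\A$ is a complete intersection. Let $(\Lambda W,d_0)$ be its Koszul model, and let $\psi:(\Lambda W,d_0)\to\B$ be a quasi-isomorphism (cf. Section \ref{SS:rht}). Fix an inner product in each degree of $\Lambda W$. The map $\psi$ is an approximate model of $M_i$, and we now correct it to an exact one.

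\begin{proposition}\label{P:deform}
For almost all $i$, there are a differential $D_i$ on $\Lambda W$ and a morphism of differential graded algebras $\varphi_i:(\Lambda W,D_i)\to\B_i$, such that $D_i\to d_0$ and the sequence $(\varphi_i)$ represents $\psi$.
\end{proposition}

\begin{proof}
Let $\Hom^k$ denote linear maps of degree $k$. A point $u=(D,\varphi)$ of the Banach space $\Hom^1(W,\Lambda W)\oplus\Hom^0(W,\B_i)$ extends to a derivation $D$ of $\Lambda W$ and an algebra homomorphism $\varphi:\Lambda W\to\B_i$. We look for a zero of
\[
\Phi_i(u)=(D^2,\ d\varphi-\varphi D)|_W\in\Hom^2(W,\Lambda W)\oplus\Hom^1(W,\B_i).
\]
This is a polynomial map, whose degree and coefficients are bounded independently of $i$.

Choose bounded maps $\psi_i:W\to\B_i$ representing $\psi$, and let $s_i=\|\Phi_i(d_0,\psi_i)\|+1/i$, so that $s_i\to0$. By Section \ref{SS:ekeland}, there are points $u_i=(D_i,\varphi_i)$ within distance $\sqrt{s_i}$ of $(d_0,\psi_i)$ such that $t_i:=\|\Phi_i(u_i)\|\leq s_i$ and
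\begin{equation}\label{E:ekeland}
\|\Phi_i(v)\|\geq t_i-\sqrt{s_i}\,\|v-u_i\|\qquad\text{for all }v.
\end{equation}
It is enough to show that $t_i=0$ for almost all $i$. Suppose this is not the case, and let
\[
a_i=D_i^2/t_i,\qquad b_i=(d\varphi_i-\varphi_iD_i)/t_i.
\]
Then $a_i$ is a derivation, $b_i$ is a derivation along $\varphi_i$, and both are uniformly bounded on $W$. They satisfy $D_ia_i=a_iD_i$ and $db_i+b_iD_i+\varphi_ia_i=0$. In the limit we get a derivation $a$ of $\Lambda W$, and a derivation $b:\Lambda W\to\B$ along $\psi$, with
\begin{equation}\label{E:cocycle}
d_0a=ad_0,\qquad db+bd_0+\psi a=0.
\end{equation}

We claim that there are a derivation $\alpha$ of degree $1$, and a derivation $\beta$ along $\psi$ of degree $0$, such that
\begin{equation}\label{E:linear}
d_0\alpha+\alpha d_0=a,\qquad d\beta-\beta d_0-\psi\alpha=b.
\end{equation}
Both sides of each equation are derivations, so it suffices to solve them on generators. We treat the $x_j$ and $z_k$ first, and then the $y_j$. Thus, when we come to a generator $w$, the equations already hold on $d_0w$. Let
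\[
m=a(w)-\alpha(d_0w),\qquad e=b(w)+\beta(d_0w).
\]
By \eqref{E:cocycle}, and by \eqref{E:linear} on $d_0w$, we have $d_0m=0$ and $de=-\psi(m)$. Since $\psi$ is injective in cohomology, we can choose $\alpha(w)$ with $d_0\alpha(w)=m$. Then $e+\psi\alpha(w)$ is closed. Since $\psi$ is surjective in cohomology, we can change $\alpha(w)$ by a cocycle so that $e+\psi\alpha(w)$ is exact. Taking $\beta(w)$ to be a primitive proves the claim.

Represent $(\alpha,\beta)|_W$ by a bounded sequence $\gamma_i$. The left-hand sides of \eqref{E:linear} are the limit of the derivative of $\Phi_i$ at $u_i$ in the direction $\gamma_i$. Therefore Taylor's formula gives
\[
\|\Phi_i(u_i-t_i\gamma_i)\|\leq o(t_i)+Ct_i^2=o(t_i).
\]
On the other hand, \eqref{E:ekeland} bounds this quantity from below by $t_i(1-C\sqrt{s_i})$, a contradiction.
\end{proof}

In general $(\Lambda W,D_i)$ is not minimal. Let $L_i:W\to W$ denote the linear part of $D_i$, so that $L_i^2=0$. Generators of degree one, which occur for example for collapsing Berger spheres, are dealt with in the next lemma.

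\begin{lemma}\label{L:degreeone}
If the $M_i$ are simply connected, then $L_i$ is injective on $W^1$ for almost all $i$.
\end{lemma}

\begin{proof}
Suppose that $K_i=W^1\cap\ker L_i$ is non-zero for almost all $i$. We will find $w_i\in K_i$ with $1\leq|w_i|\leq C$ and $P_i\varphi_i(w_i)\to0$. This is a contradiction, because $P\psi$ is injective on $W^1$.

For $w\in K_i$ we have $D_iw\in\Lambda^2W^1$. The component of the equation $D_i^2w=0$ in $W^1\otimes W^2$ shows that in fact $D_iw\in\Lambda^2K_i$. Hence $D_i$ defines a Lie algebra structure on $K_i^*$, and $\theta=\varphi_i|_{K_i}$ is a $K_i^*$-valued $1$-form satisfying the Maurer-Cartan equation. Let $\kappa_i$ be the largest absolute value of a structure constant in an orthonormal basis. Since $d_0W^1=0$, we have $\kappa_i\to0$.

If $\kappa_i=0$, let $w_i$ be any unit vector of $K_i$. Then $\varphi_i(w_i)$ is closed, hence exact, and $P_i\varphi_i(w_i)\in d\A_i^0=0$.

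If $\kappa_i>0$, write $\operatorname{ad}\theta=\kappa_i\Theta$. The matrix of $1$-forms $\Theta$ is uniformly bounded, and one of its entries is $\varphi_i(w_i)$ with $1\leq|w_i|\leq C$. The connection form $\kappa_i\Theta$ is a uniform limit of smooth ones whose curvatures tend uniformly to zero. Its holonomy along contractible loops is therefore trivial. Since $M_i$ is simply connected, there is a $C^1$ matrix-valued function $U$ with $dU=\kappa_iU\Theta$, which equals the identity at one point. The diameter bound gives $|U-I|\leq C\kappa_i$, so $\|\Theta-\kappa_i^{-1}dU\|_\infty\leq C\kappa_i$. As $P_i\,dU=dP_iU=0$, we conclude that $P_i\Theta\to0$.
\end{proof}

We now have all the ingredients for the general result.

\begin{proof}[Proof of Theorem \ref{T:general}]
Statements (1) and (2) are contained in Lemma \ref{L:curvature} and Proposition \ref{P:limit}. To prove (3), let $k$ be the top degree of $W$, and let $N=k+n$.

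The maps $P_i\varphi_i:(\Lambda W,D_i)\to\A_i$ are chain maps between complexes of fixed, finite dimension in each degree. In orthonormal bases they converge, together with the differentials, to the quasi-isomorphism $P\psi$. Exactness of the mapping cone in finitely many degrees is an open condition. Hence, for almost all $i$, the map $\varphi_i$ induces isomorphisms in cohomology in degrees at most $N$.

Write $W=Y\oplus L_iY\oplus W'$, where $\ker L_i=L_iY\oplus W'$. By Lemma \ref{L:degreeone}, $W'$ lies in degrees between $2$ and $k$. The spaces $Y$, $D_iY$ and $W'$ freely generate $\Lambda W$. Let $I$ be the differential ideal generated by $Y$ and $D_iY$. The filtration by powers of $I$ is finite in each degree, and its associated graded complex is the tensor product of $\Lambda W/I$ with the contractible algebra $\Lambda(Y\oplus D_iY)$. Therefore the projection
\[
(\Lambda W,D_i)\longrightarrow\Lambda W/I=\Lambda W'
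\]
is a quasi-isomorphism.

The algebra $\Lambda W'$ has generators of degree at least $2$ and a decomposable differential, so it is a minimal Sullivan algebra. By the lifting lemma \cite[Lemma 12.4]{FHT01}, the projection has a section. Composing with $\varphi_i$, we get a morphism $\Lambda W'\to\B_i$ which is an isomorphism in cohomology in degrees at most $N$. Thus $W'$ agrees in degrees less than $N$ with the space of generators of the minimal model of $M_i$. In particular $\pi_j(M_i)\otimes\Q=0$ for $k<j<k+n$, and $M_i$ is rationally elliptic by Theorem \ref{T:gap}.

All three statements hold along the ultrafilter, and hence along a common subsequence.
\end{proof}

\section{Manifolds of positive sectional or Ricci curvature}\label{S:positive}

In this section we use statement (1) of Theorem \ref{T:general} to determine the identity component $H_0$ of $H$. The curvature may blow up at different rates in different directions, so one cannot simply pass to a limit of normalized curvature operators. The next lemma gets around this. The averaging argument in its proof is the one used by Simons for holonomy systems \cite{Sim62}.

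\begin{lemma}\label{L:symmetric}
Let $H\subseteq\SO(n)$ be a closed subgroup. Suppose there are algebraic curvature operators $R_i\geq0$ on $\R^n$ with $\Ric(R_i)\geq\delta>0$ and $\tr(R_i|_{\h^\perp})\to0$. Then $\h$ acts on $\R^n$ as the isotropy algebra of a compact, simply connected symmetric space $S$, and $(\Lambda^*\R^n)^{H_0}\cong H^*(S;\R)$. If moreover $\sec(R_i)\geq\delta$, then $S$ has rank one.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the convex cone of non-negative algebraic curvature operators with image in $\h$. Averaging an element of maximal rank over $H$, we get an $H$-invariant $\bar R\in\mathcal K$ whose image $\h'$ contains the image of every element of $\mathcal K$. Let $E$ be the space of vectors annihilated by $\h'$, and let $V=E^\perp$. Both are $H$-invariant, and $\h'\subseteq\so(V)$.

Extend the bracket of $\h'$ to $\g=\h'\oplus V$ by
\[
[X,v]=Xv,\qquad[v,w]=\bar R(v\wedge w).
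\]
The Jacobi identity follows from the Bianchi identity and the invariance of $\bar R$. The inner product which equals $\langle\bar R^{-1}\cdot,\cdot\rangle$ on $\h'$ and the given one on $V$ is $\operatorname{ad}$-invariant. The center is trivial, since $\h'$ acts faithfully on $V$ and annihilates no non-zero vector. Thus $\g$ is compact and semisimple, and $(\g,\h')$ is a symmetric pair.

Every $X\in\h$ acts on $\g$ as a derivation which preserves the two summands. This derivation is inner, so it is given by an element of $\h'$. Consequently
\[
\h=\h'\oplus\h'',\qquad\h''\subseteq\so(E).
\]

We claim that $E=0$. By the choice of $\bar R$, no non-zero, non-negative algebraic curvature operator on $E$ has image in $\h''$. By compactness, there is $C$ such that every non-negative algebraic curvature operator $R'$ on $E$ satisfies
\[
\tr R'\leq C\tr(R'|_{\so(E)\cap(\h'')^\perp}).
\]
We apply this to the restriction of the curvature tensor $R_i$ to $E$. Since $V\wedge E$ and $\so(E)\cap(\h'')^\perp$ are both orthogonal to $\h$, we get
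\[
\delta\dim E\leq\tr(\Ric(R_i)|_E)=\tr(R_i|_{V\wedge E})+2\tr(R_i|_{\Lambda^2E})\leq(1+2C)\tr(R_i|_{\h^\perp})\longrightarrow0.
\]
Hence $E=0$ and $\h=\h'$. Let $S$ be the simply connected symmetric space of $(\g,\h)$. By Cartan's theorem, its real cohomology is the algebra of invariant forms $(\Lambda^*\R^n)^{H_0}$.

Finally, if $S$ has rank at least two, there are orthonormal vectors $v,w$ with $\bar R(v\wedge w)=0$. Then $v\wedge w\in\h^\perp$, so the sectional curvature of $R_i$ on this plane is at most $\tr(R_i|_{\h^\perp})$. This is incompatible with $\sec(R_i)\geq\delta$.
\end{proof}

In low dimensions, the other components of $H$ cause no trouble.

\begin{lemma}\label{L:low}
If $H$ is as in Lemma \ref{L:symmetric} and $n\leq7$, then $\A=(\Lambda^*\R^n)^H$ is a complete intersection.
\end{lemma}

\begin{proof}
The algebra $\A\subseteq H^*(S;\R)$ is closed under the Hodge star, so it satisfies Poincar\'e duality. If $\dim\A\leq4$, then $\A$ is singly generated, or is the cohomology of a product of two spheres, or has the form $\R[x,y]/(xy,x^2-y^2)$. All of these are complete intersections, so we may assume that $\dim\A>4$.

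The irreducible factors of $S$ are among the spheres, $\CP^2$, $\CP^3$, $\operatorname{SU}(3)/\SO(3)$ and $\SO(5)/(\SO(2)\times\SO(3))$. Since the total Betti number of $S$ exceeds $4$, the space $S$ is one of
\[
\CP^2\times S^2,\qquad\CP^2\times S^3,\qquad S^2\times S^2\times S^2,\qquad S^2\times S^2\times S^3.
\]
Their cohomology algebras are complete intersections, so we may also assume that $\A\neq H^*(S;\R)$. None of these spaces has cohomology in degree $n/2$, so $\dim\A$ is even. This excludes the first two, and gives $\dim\A=6$ for the last two.

Let $x,y,z$ be the volume forms of the three factors. The group $H$ permutes the irreducible summands of $\h$ and preserves the orientation. Thus it acts on $x,y,z$ by signed permutations which preserve degrees and fix $xyz$. Since $\dim\A=6$, the fixed subspace in the span of $x,y,z$ is a plane, so $H$ acts there through a single reflection. A change of one sign does not fix $xyz$. Hence, up to relabelling and signs, the reflection exchanges two classes $x,y$ of degree two. Then $\A$ is generated by $x+y$ and $z$, and it is the cohomology of $\CP^2\times S^2$ or of $\CP^2\times S^3$.
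\end{proof}

We conclude with the two main results. By Myers' theorem, it is enough to prove them in the form given in Remark \ref{R:measure}(3).

\begin{proof}[Proof of Theorem \ref{T:ric}]
Suppose there are counterexamples $M_i$ with fixed $n,D,\delta$ and with $\epsilon=1/i$. They form an admissible sequence, and we pass to the subsequence given by Theorem \ref{T:general}. For large $i$, the set $G_i$ contains a point at which $\Ric\geq\delta$. In a suitable frame at this point, the operators $R_i=\Rm+\eta_i\operatorname{Id}$ satisfy the assumptions of Lemma \ref{L:symmetric}. Therefore
\[
b_p(M_i)\leq\dim\A^p\leq\dim(\Lambda^p\R^n)^{H_0}=b_p(S).
\]
If $n\leq7$, then $\A$ is a complete intersection by Lemma \ref{L:low}, and $M_i$ is rationally elliptic by Theorem \ref{T:general}(3). This contradicts the choice of the $M_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sec}]
We argue in the same way, this time choosing points of $G_i$ at which $\sec\geq\delta$. By Lemma \ref{L:symmetric}, $S$ has rank one, so $(\Lambda^*\R^n)^{H_0}$ is generated by one element $\sigma$. Every element of $H$ sends $\sigma$ to $\pm\sigma$, and hence $\A$ is generated by $\sigma$ or by $\sigma^2$. By Theorem \ref{T:general}(2), $H^*(M_i;\Q)$ is generated by one element, again a contradiction.

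Finally, a finite dimensional algebra with one generator is a complete intersection. If it is the cohomology of $M$, then its Koszul model is the minimal model of $M$ by Section \ref{SS:rht}, and so $M$ is rationally elliptic.
\end{proof}

\end{document}
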